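\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=30mm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\T}{\mathbb T}
\newcommand{\N}{\mathbb N}\newcommand{\E}{\mathbb E}
\newcommand{\al}{\alpha}\newcommand{\be}{\beta}\newcommand{\dl}{\delta}
\newcommand{\eps}{\varepsilon}\newcommand{\kk}{\kappa}\newcommand{\g}{\gamma}
\newcommand{\ld}{\lambda}\newcommand{\Ld}{\Lambda}\newcommand{\s}{\sigma}
\newcommand{\ta}{\theta}\newcommand{\Ta}{\Theta}\newcommand{\Dl}{\Delta}
\newcommand{\dt}{\partial_t}\newcommand{\les}{\lesssim}\newcommand{\ges}{\gtrsim}
\newcommand{\ft}{\widehat}\newcommand{\wt}{\widetilde}\newcommand{\cj}{\overline}
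\newcommand{\jb}[1]{\langle #1\rangle}\newcommand{\ind}{\mathbf 1}
\newcommand{\pp}{\mathfrak p}\newcommand{\I}{\mathcal I}\newcommand{\A}{\mathcal A}
\newcommand{\W}{\mathcal W}\newcommand{\LL}{\mathcal L}\newcommand{\NN}{\mathcal N}
\newcommand{\HH}{\mathcal H}\newcommand{\EE}{\mathcal E}
\DeclareMathOperator{\im}{Im}\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Small mass limit of the sine-Gordon model]
{Smoluchowski-Kramers approximation for the two-dimensional sine-Gordon model up to $4\pi$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the damped sine-Gordon equation on the two-dimensional torus, with mass $\eps^2$ and space-time white noise forcing. Zine proved that its renormalized solutions converge as $\eps\to0$ to those of the parabolic sine-Gordon model when $\be^2<2\pi$. We prove this for all $\be^2<4\pi$, almost surely, on every bounded time interval, and for all initial data of Sobolev regularity $s>\be^2/4\pi$. We also find the exact size of the error: for small $\s>0$, its norm in $C([0,T];H^{-\s})$ is asymptotic to an explicit deterministic multiple of $\eps^\s$.
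\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Smoluchowski-Kramers approximation}
For $\eps\in[0,1]$ and $\be>0$, consider the following equation on $\R_+\times\T^2$, where $\T^2=(\R/2\pi\Z)^2$:
\begin{equation}\label{SG}
\begin{cases}
\eps^2\dt^2u+\dt u+(1-\Dl)u\,+:\!\sin(\be u)\!:\ =\sqrt2\,\xi,\\
(u,\dt u)|_{t=0}=(\phi_0,\phi_1).
\end{cases}
\end{equation}
Here $\xi$ is a space-time white noise, and the colons indicate the renormalization recalled below. When $\eps=0$, the condition on $\dt u$ is dropped and \eqref{SG} is the parabolic sine-Gordon model. The Smoluchowski-Kramers approximation is the assertion that the solution for $\eps>0$ converges to the solution for $\eps=0$.

For equations that need no renormalization, the subject goes back to Cerrai and Freidlin \cite{CF}; see \cite{BL} for rates. Singular equations with polynomial nonlinearities were treated in \cite{FHI,Z1,CLL}. For \eqref{SG}, Zine \cite[Theorem 1.9]{Z1} proved the approximation under the assumptions
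\begin{equation}\label{old}
\be^2<2\pi,\qquad (\phi_0,\phi_1)\in\HH^s:=H^s(\T^2)\times H^{s-1}(\T^2),\quad s>1-\tfrac{\be^2}{4\pi}.
\end{equation}

The restriction on $\be$ comes from the wave equation. For $\eps=0$, a first order expansion works for $\be^2<4\pi$ \cite{HS}; regularity structures give local solutions for $\be^2<8\pi$ \cite{HS,CHS}, and these are global for $\be^2<6\pi$ \cite{BC}. For $\eps=1$, the range $\be^2<2\pi$ was obtained in \cite{ORSW2} for Gibbsian data and in \cite{GHOZ} for deterministic data; see also \cite{ORSW1}. Zine \cite{Z2} then reached $\be^2<2\pi\big(1+\frac{3\sqrt{241}-41}{122}\big)\approx2.046\pi$ for Gibbsian data, and identified $6\pi$ as a critical value for the hyperbolic model. We know of no result in the literature on the limit $\eps\to0$ in \eqref{SG} for $\be^2\ge2\pi$.

\subsection{Result and outline of the approach}
Let $\Psi_\eps$ solve \eqref{SG} without the nonlinearity and with zero data. Let $\Phi_\eps$ solve it with neither nonlinearity nor noise, and with data $(\phi_0,\phi_1)$. Fix a smooth $\chi:\R\to[0,1]$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$, and put $\chi_\Ld=\chi(\jb\nabla/\Ld)$ for $\Ld\in\N$. As in \cite{Z1}, we let $u_{\eps,\Ld}$ be the global solution of
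\begin{equation}\label{SGreg}
\eps^2\dt^2u+\dt u+(1-\Dl)u+e^{\frac{\be^2}2\E[(\chi_\Ld\Psi_\eps(t,x))^2]}\sin(\be u)=\sqrt2\,\chi_\Ld\xi
\end{equation}
with data $(\phi_0,\phi_1)$. The solution of \eqref{SG} is by definition the limit of $u_{\eps,\Ld}$ as $\Ld\to\infty$. Throughout the paper,
\[\al=\frac{\be^2}{4\pi}.\]

\begin{theorem}\label{THM}
Let $0<\be^2<4\pi$, $s>\al$, $T>0$ and $\s>0$. Almost surely, the following statements hold for all $(\phi_0,\phi_1)\in\HH^s$.

\smallskip\noindent
\textup{(i)} As $\Ld\to\infty$, $u_{\eps,\Ld}$ converges in $C([0,T];H^{-\s}(\T^2))$, uniformly in $\eps\in[0,1]$. The limit has the form $u_\eps=\Psi_\eps+\Phi_\eps+v_\eps$, with $v_\eps\in C([0,T];L^2(\T^2))$.

\smallskip\noindent
\textup{(ii)} For every $\dl<\min(s,1)-\al$, we have $\sup_{0<\eps\le1}\eps^{-\dl}\|v_\eps-v_0\|_{C_TL^2_x}<\infty$.

\smallskip\noindent
\textup{(iii)} We have $u_\eps\to u_0$ in $C([0,T];H^{-\s}(\T^2))$ as $\eps\to0$. If $\s<\min(s,1)-\al$, then
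\begin{equation}\label{exact}
\lim_{\eps\to0}\eps^{-\s}\|u_\eps-u_0\|_{C_TH^{-\s}_x}=\pi\Big(\frac{2^{1-\s}}{\sin\pi\s}\Big)^{1/2}.
\end{equation}
\end{theorem}

\begin{remark}
Theorem \ref{THM} doubles the range of $\be^2$ in \eqref{old}. Within that range it admits rougher data, since $\al<\frac12<1-\al$ there. By (i) and (iii), $u_{\eps,\Ld}\to u_0$ as $(\eps,\Ld)\to(0,\infty)$, with no relation required between the two parameters.
\end{remark}

\begin{remark}
The theorem covers the whole range in which the limiting equation is solved by a first order expansion. In view of \cite{Z2}, one may expect the approximation to hold for all $\be^2<6\pi$. We do not prove this: for $\be^2\ge4\pi$, further stochastic objects are needed already at $\eps=0$ \cite{HS}. We also do not claim that the exponent in (ii) is optimal.
\end{remark}

The remainder $v$ solves an equation with forcing $-\im(\Ta e^{i\be(\Phi_\eps+v)})$, where the imaginary chaos $\Ta=\,:\!e^{i\be\Psi_\eps}\!:$ has regularity $-\al$. The wave propagator gains one derivative, so estimating this product at a fixed time requires $\al<\frac12$. Our proof works in space-time and has three ingredients.

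First, the part of $\Ta$ at frequency $N$ and within distance $L$ of the light cone has size about $N^\al(L/N)^{1/2}$, at least for $\al\ge\frac34$. A gain of half a derivative near the cone was found in \cite{Z2}, in an $L^2$-based norm and for $\eps=1$. We need it in $L^\infty$ and uniformly in $\eps$. To get it, we decompose $\Ta$ into martingale increments over scales (compare \cite{LRV}), and combine the Gaussian Poincar\'e inequality with the charge cancellation bound of \cite{HS,ORSW1}.

Second, we expand $e^{i\be v}$ as in Bony's paralinearization \cite{Bony}. The quadratic error is acceptable if $v$ has almost half a derivative in $L^4$. The local smoothing theorem of Guth, Wang and Zhang \cite{GWZ} lets us propagate this information.

Third, a quadratic error does not by itself yield global bounds. We therefore split $\Phi_\eps+v=y_1+y_2$, where $y_1$ is measured in $L^4$ and $y_2$ is smoother but only measured in $L^2$. The quadratic error contributes only to $y_2$. Since the exponential is bounded, $y_2$ enters the $L^4$ estimates only through the square root of its norm, and the resulting a priori estimate is linear.

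Section \ref{S2} contains notation and quoted results. Section \ref{S3} treats the linear objects, and Section \ref{S4} the imaginary chaos. The nonlinear estimates and the proof of Theorem \ref{THM} are in Section \ref{S5}.

\section{Notations and preliminary lemmas}\label{S2}

\subsection{Notations}
By lowering $s$ if necessary, we may assume $\al<s<1$. We fix $\kk>0$, as small as we wish in terms of $\al$ and $s$, and set $\ta=\frac12-\kk$. In particular $2\ta\ge s$. In exponents such as $K^{C\kk}$, the constant $C$ is absolute. Implicit constants may depend on $\be,s,\s,T,\kk$ and on moment exponents, but not on $\eps$, $\Ld$ or the dyadic parameters $J,K,L,N\ge1$.

Fourier coefficients refer to the basis $(2\pi)^{-1}e^{in\cdot x}$, and $\Pi_K$ is the sharp projection onto $\{\jb n\le K\}$. We write $\|\cdot\|_q$ for the norm of $L^q(\R\times\T^2)$, and $\jb{f,g}=\int_{\R\times\T^2}fg$. The spectrum of a function is the support of its Fourier transform.

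\subsection{Tools from probability and harmonic analysis}
We use the Gaussian Poincar\'e inequality \cite{Pi}: if $Y$ is a functional of a Gaussian family and $|DY|$ is the Hilbert norm of its Malliavin derivative, then
\begin{equation}\label{poinc}
\|Y-\E Y\|_{L^p(\Omega)}\les\big\||DY|\big\|_{L^p(\Omega)},\qquad 2\le p<\infty.
\end{equation}
Suprema over parameters are handled by the next lemma.

\begin{lemma}\label{kol}
Let $Y(a)$ be a continuous Banach-valued random field indexed by a subset of $\R^k$ which is a box of bounded size. Let $C_1,c_1>0$, $H\ge1$ and $B\ge H^{-C_1}$. Suppose that, for all finite $p$,
\[\|Y(a)\|_{L^p(\Omega)}\les B,\qquad \|Y(a)-Y(a')\|_{L^p(\Omega)}\les H^{C_1}|a-a'|^{c_1}.\]
Then $\|\sup_a\|Y(a)\|\|_{L^p(\Omega)}\les_\nu H^\nu B$ for all finite $p$ and all $\nu>0$. Consequently, if at most $O(H^{C_1})$ such fields are given for each dyadic $H$, with uniform constants, then almost surely $\sup_a\|Y(a)\|\les_{\omega,\nu}H^\nu B$ for all of them at once.
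\end{lemma}

\begin{proof}
Interpolation bounds the increments by $BH^{2C_1\eta}|a-a'|^{c_1\eta}$ for any $\eta\in(0,1)$. Take $\eta$ small and apply Kolmogorov's criterion with $p$ large. The last assertion follows from the Borel-Cantelli lemma.
\end{proof}

By \cite[Theorem 1.2]{GWZ}, a solution of the free wave equation on $\R^{1+2}$ satisfies, for every $\nu>0$,
\[\|u\|_{L^4([1,2]\times\R^2)}\les_\nu\|u(0)\|_{W^{\nu,4}}+\|\dt u(0)\|_{W^{\nu-1,4}}.\]
Rescale and sum over dyadic time intervals. If $f$ has spectrum in $\{|\xi|\les N\}$ and $\ell\ge N^{-1}$, we get
\begin{equation}\label{LS}
\int_{-\ell}^\ell\|e^{it|\nabla|}f\|_{L^4(\R^2)}^4\,dt\les\ell\,(N\ell)^\kk\|f\|_{L^4(\R^2)}^4.
\end{equation}

\section{The linear objects}\label{S3}

\subsection{Convergence of the linear flows}
Let $d_\eps(t,n)$ solve $\eps^2d''+d'+\jb n^2d=0$ for $t>0$, with $d(0)=0$ and $d'(0)=\eps^{-2}$. Set $d_0=e^{-t\jb n^2}$ and $m_\eps=d_\eps+\eps^2d_\eps'$, and extend these functions by zero to $t<0$. The usual energy identities give, for $t>0$,
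\begin{equation}\label{energy}
\int_0^\infty\! d_\eps^2=\frac1{2\jb n^2},\quad \eps^2\!\int_0^\infty\!(d_\eps')^2\le\frac12,\quad \eps\jb n|d_\eps|\le1,\quad |m_\eps|\le1,\quad m_\eps'=-\jb n^2d_\eps.
\end{equation}
With $B_n$ the Fourier coefficients of the cylindrical Wiener process $W=\int_0^t\xi$, we have
\[\ft\Psi_\eps(t,n)=\sqrt2\int_0^td_\eps(t-t',n)\,dB_n(t'),\qquad
\ft\Phi_\eps(t,n)=m_\eps(|t|,n)\ft\phi_0(n)+\eps^2d_\eps(|t|,n)\ft\phi_1(n),\]
where $\Phi_\eps$ has been extended evenly in time.

The Duhamel operator $\I_\eps$ is convolution in time with $d_\eps$. It is the space-time multiplier $1/\pp_\eps(i\tau,n)$, where $\pp_\eps(z,n)=\eps^2z^2+z+\jb n^2$. We abbreviate $\pp_\eps=\pp_\eps(i\tau,n)$. We have $|\pp_\eps|\ge|\tau|$. Distinguishing whether or not $2\eps^2\tau^2\le\jb n^2$, we get
\begin{equation}\label{plow}
|\pp_\eps|\ges|\tau|+\jb n\min(\jb n,\eps^{-1})\ge|\tau|+\jb n.
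\end{equation}
For $\eps>0$, both roots of $\pp_\eps(\cdot,n)$ have negative real part, and one of them has real part at most $-1/(2\eps^2)$. Hence, for all $\eps\in[0,1]$,
\begin{equation}\label{plam}
|\pp_\eps(\ld+i\tau,n)|\ge\max(|\pp_\eps|,\ld/2),\qquad\ld\ge0.
\end{equation}
Finally, $|\pp_\eps^{-1}-\pp_{\eps'}^{-1}|\le\min(|\eps^2-\eps'^2|,2/|\tau|)$. It follows that
\begin{equation}\label{ddiff}
\|d_\eps-d_{\eps'}\|_{L^2_t}^2\les|\eps^2-\eps'^2|,\qquad
\|(\I_\eps-\I_0)F\|_2+\eps\|(\I_\eps-\I_0)F\|_{L^\infty_tL^2_x}\les\eps^2\|F\|_2.
\end{equation}
Similarly $\|d_\eps(\cdot+h)-d_\eps\|_{L^2_t}^2\les|h|$, so that
\begin{equation}\label{psi}
\E|\ft\Psi_\eps(t,n)|^2\le\jb n^{-2},\qquad
\E|\ft\Psi_\eps(t,n)-\ft\Psi_{\eps'}(t',n)|^2\les|\eps^2-\eps'^2|+|t-t'|.
\end{equation}
By Kolmogorov's criterion, $(\eps,t)\mapsto\Psi_\eps(t)\in H^{-\s}$ is almost surely continuous on $[0,1]\times[0,T]$ for every $\s>0$.

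\begin{lemma}\label{lin}
\textup{(i)} With constants depending linearly on $\|(\phi_0,\phi_1)\|_{\HH^s}$,
\[\|\Phi_\eps\|_{H^s(\R\times\T^2)}\les1,\qquad\|\Phi_\eps-\Phi_0\|_2\les\eps,\qquad\|\Phi_\eps-\Phi_0\|_{L^\infty_tH^{-\s}_x}\les\eps^{\min(1,s+\s)}.\]
\textup{(ii)} If $0<\s<1$, then almost surely $\eps^{-\s}\|\Psi_\eps-\Psi_0\|_{C_TH^{-\s}_x}$ tends to the right-hand side of \eqref{exact} as $\eps\to0$.
\end{lemma}

\begin{proof}
(i) Put $c_n=|\ft\phi_0(n)|+\jb n^{-1}|\ft\phi_1(n)|$. By \eqref{energy}, $\|\ft\Phi_\eps(\cdot,n)\|_{L^2_t}\les c_n$ and $\|\dt\ft\Phi_\eps(\cdot,n)\|_{L^2_t}\les\jb nc_n$. This gives the first bound. The Fourier transform in time of $m_\eps-m_0$ is $i\tau\eps^2\jb n^2/(\pp_\eps\pp_0)$. Together with \eqref{energy} and \eqref{ddiff}, this shows that
\[\|m_\eps-m_0\|_{L^2_t}\les\min(\eps^2\jb n,\eps+\jb n^{-1})\les\eps,\qquad\|m_\eps'-m_0'\|_{L^2_t}\les\eps\jb n^2.\]
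Hence $|m_\eps-m_0|\les\min(1,\eps\jb n)$. The other two bounds follow, since $\eps^2\|d_\eps\|_{L^2_t}$ and $\eps^2\|d_\eps\|_{L^\infty_t}$ are at most $\eps/\jb n$.

(ii) Let $Y(\eps,t)=\|\Psi_\eps(t)-\Psi_0(t)\|_{H^{-\s}}$ and $V(\eps,t)=\E Y(\eps,t)^2$. By scaling,
\[2\int_0^t(d_\eps-d_0)^2=\eps^2G(\eps^{-2}t,\eps\jb n),\]
where $G$ is continuous and increasing in its first variable. By \eqref{energy} and the identity $\int_0^\infty d_\eps d_0=1/\pp_\eps(\jb n^2,n)$, we have $G(\infty,\rho)=2/(2+\rho^2)$. So $V$ increases in $t$, and a Riemann sum argument gives
\[\eps^{-2\s}V(\eps,T)\longrightarrow\int_{\R^2}\frac{2|\xi|^{-2\s}}{2+|\xi|^2}\,d\xi=\frac{2^{1-\s}\pi^2}{\sin\pi\s}.\]
By \eqref{ddiff}, $Y(\eps,t)$ is an $O(\eps)$-Lipschitz function of the noise. Thus \eqref{poinc} gives $\|Y-V^{1/2}\|_{L^p(\Omega)}\les\eps$. Apply Lemma \ref{kol} on each dyadic range of $\eps$, with $H\sim\eps^{-1}$, using \eqref{psi} for the increments. Almost surely, $\sup_{t\le T}|Y-V^{1/2}|=o(\eps^\s)$.
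\end{proof}

\subsection{Decomposition near the light cone}
All operators in this subsection depend on $\eps$. Write
\[\zeta=(\eps\tau,n),\qquad\mu=\big|\eps|\tau|-|n|\big|,\qquad\dl_hf(t,x)=f(t-\eps h_0,x-h')-f(t,x),\]
where $h=(h_0,h')\in\R^3$. Let $S_N$ and $Q_L$ be the multipliers $\chi(|\zeta|/N)$ and $\chi(\mu/L)$. Put $P_1=S_1$ and $P_N=S_N-S_{N/2}$. For $N\ge16$, put $\wt P_N=S_{2N}-S_{N/4}$, so that $\wt P_NP_N=P_N$. There are Schwartz functions $k_0,k$ on $\R^3$ such that
\begin{equation}\label{kern}
S_Nf-f=\int k_0(h)\,\dl_{h/N}f\,dh,\qquad\wt P_Nf=\int k(h)\,\dl_{h/N}f\,dh.
\end{equation}

Let $L_0$ be the smallest dyadic number which is at least $\eps^{-1}$, with $L_0=\infty$ if $\eps=0$. If $N<16L_0$, set $T_{N,N}=P_N$. If $N\ge16L_0$, set
\[T_{N,L_0}=P_NQ_{L_0},\quad T_{N,L}=P_N(Q_L-Q_{L/2})\ \ (L_0<L\le N/16),\quad T_{N,N}=P_N(1-Q_{N/16}).\]
Let $\A_\eps$ be the set of pairs $(N,L)$ that occur. Then $\sum_{\A_\eps}T_{N,L}=1$. We call $T_{N,L}$ a \emph{cone piece} if $L<N$; on its support, $|n|$ and $\eps|\tau|$ are at least $N/5$. Each $T_{N,N}$ is convolution with a measure of mass $O(1)$. On the support of $T_{N,L}$ we have $\mu\les L$, and
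\begin{equation}\label{sep}
\mu\ge L/16\quad\text{if }N\ge16L_0\text{ and }L>L_0.
\end{equation}
Since $L\ge\min(N,L_0)$, it follows that
\begin{equation}\label{overlap}
T_{N',L'}T_{N,L}\ne0\quad\Longrightarrow\quad N'\sim N\text{ and }L'\les L.
\end{equation}

\begin{lemma}\label{mult}
Let $(N,L)\in\A_\eps$. Then $|\pp_\eps|\ges NL$ on the support of $T_{N,L}$. The operators $T_{N,L}$ and $NL\,T_{N,L}\I_\eps$, and their adjoints, have norm $O(N^\kk)$ on $L^4$ and on $L^{4/3}$.
\end{lemma}

\begin{proof}
If $N<16L_0$, the lower bound follows from \eqref{plow}. If $N\ge16L_0$ and $L=L_0$, use $|\pp_\eps|\ge|\tau|$. Otherwise use $|\re\pp_\eps|\ge\mu|\zeta|-1$ and \eqref{sep}.

By duality and de Leeuw's restriction theorem \cite{Gr}, it suffices to prove the $L^4$ bounds on $\R\times\R^2$. For $L=N$ they follow from the Marcinkiewicz multiplier theorem \cite{Gr}, because $|\pp_\eps|\ges N^2+|\tau|$ on the support.

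For a cone piece we use the passage from local smoothing to cone multipliers, which is classical in spirit; compare \cite{Mo}. Rescale time so that $\eps\tau$ becomes $\tau$, and consider the part $\tau>0$, the other part being symmetric. Both symbols have the form $a\big(\frac{\tau-|\xi|}L,\frac\xi N\big)$, where $a$ is supported in $\{|y|\le2,\ \frac15\le|\xi|\le2\}$ and has uniformly bounded derivatives. For the second symbol, this uses the lower bound just proved and $\eps L\ge1$. By Fourier inversion for $a$, the image of $f$ is bounded pointwise by a multiple of
\[\iint\jb r^{-3}\jb z^{-3}\big|e^{-i(r/L)|\nabla|}\chi(|\nabla|/2N)f\big|(t+r/L,x+z/N)\,dr\,dz.\]
Take the $L^4$ norm, using Minkowski's inequality in $z$ and H\"older's inequality in $r$. After translating $t$, we apply \eqref{LS} to the $r$-integral for each fixed $t$. This gives the bound $(N/L)^\kk\|f\|_{L^4}$.
\end{proof}

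\section{The imaginary Gaussian multiplicative chaos}\label{S4}

For $\Ld\in\N\cup\{\infty\}$, with $\chi_\infty=1$, define
\[\Ta^K_{\eps,\Ld}=\ind_{[0,T]}(t):\!e^{i\be\Pi_K\chi_\Ld\Psi_\eps}\!:\,,\qquad\Ta^{1/2}_{\eps,\Ld}=\ind_{[0,T]}(t),\qquad D^K_{\eps,\Ld}=\Ta^K_{\eps,\Ld}-\Ta^{K/2}_{\eps,\Ld}.\]
Here $:\!e^{iY}\!:\,=e^{iY+\E Y^2/2}$ for a centered Gaussian $Y$. We omit the index $\Ld=\infty$. Note that $\Ta^K_{\eps,\Ld}=\Ta^K_\eps$ if $K\le\Ld$, and that $\Ta^K_{\eps,\Ld}$ does not depend on $K$ once $K\ge2\Ld$. By \eqref{psi},
\begin{equation}\label{triv}
|\Ta^K_{\eps,\Ld}|\les K^\al.
\end{equation}
We measure these objects in the norm
\[\|\Ta\|_{\W_\eps}=\sup_{(N,L)\in\A_\eps}N^{2\kk}\big(N^{-s}+N^{-\ta}L^{-s/2}\big)\|T_{N,L}\Ta\|_{L^2\cap L^\infty}.\]

\begin{proposition}\label{sto}
There is $c=c(\al,s)\in[0,s-\al)$ such that almost surely, uniformly in $\eps\in[0,1]$, $\Ld$ and $K$,
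\begin{align}
\|D^K_{\eps,\Ld}\|_{\W_\eps}&\les_\omega K^{\al-s+C\kk}(1+\eps K)^c,\label{sto1}\\
\|D^K_\eps-D^K_0\|_{\W_\eps}&\les_\omega\eps^{1-C\kk}K^{1+\al-s}\qquad\text{if }0<\eps\le K^{-1}.\label{sto2}
\end{align}
\end{proposition}

\subsection{Estimates on covariance functions}
In this subsection $\eps>0$. We set $\g=\eps^{-1}$ and use the rescaled time $r=t/\eps$. We write $z=(r,x)$ and $|z|=|r|+|x|$, where $|x|$ is the distance to $0$ in $\T^2$. The $n$th mode of the stationary solution of the linear equation has covariance $\jb n^{-2}c_n(r)$, where
\[c_n(r)=m_\eps(\eps|r|,n)=e^{-\g|r|/2}\Big(\cos\omega_nr+\frac{\g\sin\omega_n|r|}{2\omega_n}\Big),\qquad\omega_n=\big(\jb n^2-\tfrac{\g^2}4\big)^{1/2}.\]
For a fixed smooth $\psi\ge0$ supported in $\{\frac14\le|\xi|\le2\}$, let
\[C_J(z)=\frac1{4\pi^2}\sum_n\psi(n/J)\jb n^{-2}c_n(r)e^{in\cdot x}.\]

\begin{lemma}\label{cov}
Let $J\ge8\g$. Then $|C_J(z)|\les(J|z|)^{-1/2}$ and $|C_J(z)-C_J(0)|\les J|z|$. For every ball $B\subset\R\times\T^2$ of radius $d\in[J^{-1},\infty]$,
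\begin{equation}\label{ball}
\int_B|C_J|\,dz\les J^{-3/2}\min(d,\g^{-1})^{3/2}.
\end{equation}
\end{lemma}

\begin{proof}
The second bound follows from $|c_n'|\le\jb n$; see \eqref{energy}. For the others, write $\omega_n=|n|+(1-\g^2/4)/(\omega_n+|n|)$. As a function of $\xi=n/J$ on the support of $\psi$, the last term and its derivatives are $O(\g)$. Hence $e^{-\g|r|/4}e^{\pm ir(\omega_n-|n|)}$ has bounded derivatives in $\xi$, uniformly in $r$. For $a$ supported in that annulus with bounded derivatives, stationary phase gives the standard bound
\[\Big|\int_{\R^2}e^{iJ(x\cdot\xi\pm r|\xi|)}a(\xi)\,d\xi\Big|\les(1+J|r|)^{-1/2}\big(1+J\big||r|-|x|\big|\big)^{-10}.\]
By Poisson summation,
\[|C_J(r,x)|\les e^{-\g|r|/4}(1+J|r|)^{-1/2}\sum_{j\in\Z^2}\big(1+J\big||r|-|x+2\pi j|\big|\big)^{-10}.\]
The sum is $O(1+|r|)$ in general, and is $O((J|x|)^{-1/2})$ if $|x|\ge2|r|$. This proves the first bound. The integral of the sum over a disc of radius $d$ in $\T^2$ is $O\big((1+|r|)J^{-1}\min(d,|r|+J^{-1})\big)$. The integral of $|C_J(r,\cdot)|$ over that disc is therefore
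\[\les J^{-3/2}e^{-\g|r|/8}\min(d,|r|+J^{-1})^{1/2}.\]
Integration in $r$ gives \eqref{ball}.
\end{proof}

\subsection{Moment bounds}

\begin{lemma}\label{mom}
Let $2\le p<\infty$, let $g$ be deterministic, and let $t\in[0,T]$. Then
\begin{align}
\Big\|\int D^K_{\eps,\Ld}(t)\,g\,dx\Big\|_{L^p(\Omega)}&\les K^{\al-1}\|g\|_{L^2_x},\label{m1}\\
\Big\|\int(D^K_\eps-D^K_0)(t)\,g\,dx\Big\|_{L^p(\Omega)}&\les\eps K^\al\|g\|_{L^2_x},\qquad
\|(\Ta^K_\eps-\Ta^K_0)(t,x)\|_{L^p(\Omega)}\les\eps K^{1+\al}.\label{m2}
\end{align}
If $\eps K\ge16$ and $\al'>\max(\al,\frac34)$, then also
\begin{equation}\label{m3}
\|\jb{D^K_{\eps,\Ld},g}\|_{L^p(\Omega)}\les_{\al'}\eps^{1/2}K^{\al-3/2}(\eps K)^{\al'-\al}\|g\|_2.
\end{equation}
\end{lemma}

\begin{proof}
The conditional expectation of $\Ta^K$ given the modes $\jb n\le K/2$ is $\Ta^{K/2}$. We apply \eqref{poinc} conditionally, differentiating only in the modes $K/2<\jb n\le K$. By \eqref{energy}, the derivative of $\int\Ta^K(t)g\,dx$ has norm $\les K^{-1}\|\Ta^K(t)g\|_{L^2_x}$. With \eqref{triv}, this gives \eqref{m1}.

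By \eqref{psi}, the variances of $\Pi_K\Psi_\eps(t,x)$ and $\Pi_K\Psi_0(t,x)$ differ by $O(\eps K)$, and the difference of these variables is $O(\eps K)$ in $L^p(\Omega)$. This gives the second bound in \eqref{m2}. By \eqref{ddiff}, the derivative of $\int(\Ta^K_\eps-\Ta^K_0)(t)g\,dx$ has norm
\[\les K^{-1}\|(\Ta^K_\eps-\Ta^K_0)(t)g\|_{L^2_x}+\eps\|\Ta_0^K(t)g\|_{L^2_x}.\]
The first bound in \eqref{m2} now follows from Minkowski's inequality. It remains to prove \eqref{m3}.

\smallskip\noindent
\textbf{Step 1: Reduction to a quadratic form.}
We may assume that $g$ is supported in $0\le t\le T$. Let $W'$ be an independent two-sided cylindrical Wiener process. Consider the stationary linear solution driven by $dW'$ for $t<0$ and by $\chi_\Ld dW+(1-\chi_\Ld^2)^{1/2}dW'$ for $t>0$. It differs from $\chi_\Ld\Psi_\eps$ by a field independent of $W$. Hence $D^K_{\eps,\Ld}$ is the conditional expectation, given $W$, of its analogue $D^K=\Ta^K-\Ta^{K/2}$ built from the stationary solution. By Jensen's inequality and a change of the time variable, it suffices to show
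\begin{equation}\label{goal}
\Big\|\int D^Kg\,dz\Big\|_{L^p(\Omega)}\les K^{\al-3/2}(K/\g)^{\al'-\al}\|g\|_{L^2(dz)}.
\end{equation}
Take $p=2q$ with $q\in\N$, and take $\psi=1$ on $\{\frac13\le|\xi|\le1\}$ in the definition of $C_K$. Each $c_n$ is positive definite. So $C_K$ dominates, as a quadratic form, the covariance of the modes $K/2<\jb n\le K$. By \eqref{poinc}, the $p$th power of the left-hand side of \eqref{goal} is $\les\E\mathcal Q^q$, where
\[\mathcal Q=\iint(\Ta^Kg)(z)\,\cj{(\Ta^Kg)(z')}\,C_K(z-z')\,dz\,dz'\ge0.\]

\smallskip\noindent
\textbf{Step 2: Cancellation of charges.}
Let $K_0\in[4\g,8\g)$ be dyadic, and write $\Ta^K=\Ta^{K_0}\Ta'$. The two factors are independent, and $|\Ta^{K_0}|\les\g^\al$. Let $\Gamma$ be the covariance of the modes $K_0<\jb n\le K$. If $\psi$ generates a dyadic partition of unity, then $\Gamma=\sum_{K_0<J\le K}C_J+O(1)$ and $C_J(0)=\frac{\log2}{2\pi}+O(J^{-1})$. Lemma \ref{cov} therefore gives
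\[\Gamma(z-z')=-\frac1{2\pi}\log\rho(z,z')+O(1),\qquad\rho(z,z')=\min\big(1,\g(|z-z'|+K^{-1})\big).\]
Consequently,
\[0<\E\prod_{j=1}^q\Ta'(z_j)\cj{\Ta'(z_j')}
\les\bigg(\frac{\prod_{i<j}\rho(z_i,z_j)\rho(z_i',z_j')}{\prod_{i,j}\rho(z_i,z_j')}\bigg)^{2\al}
\les\sum_{\varpi\in\mathfrak S_q}\prod_{j=1}^q\rho(z_j,z'_{\varpi(j)})^{-2\al}.\]
The last inequality is the bound of \cite{HS,ORSW1}, whose proof we recall. Choose $(z_i,z_j')$ minimizing $\rho$ among pairs of an unprimed and a primed point. Since $\rho$ satisfies the triangle inequality, $\rho(z_l,z_i)\le2\rho(z_l,z_j')$ and $\rho(z_l',z_j')\le2\rho(z_l',z_i)$ for all $l$. Remove this pair and induct on $q$.

Conditioning on $\Ta^{K_0}$, we obtain
\begin{equation}\label{Qq}
\E\mathcal Q^q\les\g^{2\al q}\sum_\varpi\int\prod_{j=1}^q|g(z_j)|\,|g(z_j')|\,|C_K(z_j-z_j')|\,\rho(z_j,z'_{\varpi(j)})^{-2\al}.
\end{equation}

\smallskip\noindent
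\textbf{Step 3: Integration.}
With $d$ ranging over the dyadic numbers in $[K^{-1},\g^{-1}]$, we have
\[\rho(z,z')^{-2\al}\les1+\sum_d(\g d)^{-2\al}d^{-3}\int\ind_{B(y,d)}(z)\ind_{B(y,d)}(z')\,dy.\]
Insert this in \eqref{Qq}. The $j$th factor confines $z_j$ and $z'_{\varpi(j)}$ to a ball $B_j=B(y_j,d_j)$; for the term $1$, we let $B_j$ be the whole space and put $d_j=\g^{-1}$. For fixed balls, the integral factorizes over the pairs $(z_j,z_j')$. By Schur's test and \eqref{ball},
\[\int_{B_i}\int_{B_j}|g(z)||g(z')||C_K(z-z')|\,dz'dz\les K^{-3/2}(d_id_j)^{3/4}\|g\|_{L^2(B_i)}\|g\|_{L^2(B_j)}.\]
Each ball occurs exactly twice in the product, and $d^{-3}\int\|g\|_{L^2(B(y,d))}^2dy\les\|g\|_{L^2(dz)}^2$. Therefore
\[(\E\mathcal Q^q)^{1/q}\les\g^{2\al}K^{-3/2}\sum_d(\g d)^{-2\al}d^{3/2}\|g\|_{L^2(dz)}^2\les\g^{2\al}K^{-3}(K/\g)^{2\al'}\|g\|_{L^2(dz)}^2,\]
where we used $\al'>\max(\al,\frac34)$. This is \eqref{goal}.
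\end{proof}

\subsection{Proof of Proposition \ref{sto}}
By \eqref{psi}, $D^K_{\eps,\Ld}(t,x)$ is H\"older continuous on $[0,1]\times[0,T]\times\T^2$ in every $L^p(\Omega)$, with constants polynomial in $K$. For a given $K$, only $O(K)$ values of $\Ld$ give distinct fields. Hence Lemma \ref{kol} applies with $H=K$. We write $D=D^K_{\eps,\Ld}$ and prove \eqref{sto1} first.

\smallskip\noindent
\textbf{Case 1: $L=N$.}
The weight in the definition of $\W_\eps$ is $\les N^{2\kk-s}$. If $N\ge K$, we use \eqref{triv}. If $N<K$, we write $T_{N,N}=T_{N,N}\Pi_{4N}$ and apply \eqref{m1} to the kernel of $\Pi_{4N}$, whose $L^2$ norm is $O(N)$. Lemma \ref{kol} then gives
\[\|T_{N,N}D\|_{L^2\cap L^\infty}\les_\omega K^{\al+\kk}\min(1,N/K),\]
which suffices.

\smallskip
For the cone pieces, it is enough to estimate $P_NQ_LD$ when $\eps^{-1}\le L\le N/16$. For each $n$, the symbol of $P_NQ_L$ is a bump function in $\tau$ on two intervals of length $O(L/\eps)$. So its kernel $G$ satisfies
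\begin{equation}\label{G}
\|G(t)\|_{L^2_x}\les\frac{NL}\eps\Big(1+\frac{L|t|}\eps\Big)^{-10},\qquad\|G\|_{L^1_tL^2_x}\les N,\qquad\|G\|_2\les N(L/\eps)^{1/2}.
\end{equation}

\noindent
\textbf{Case 2: cone pieces with $N>K^{1+\kk}$.}
Lemma \ref{kol} gives $\|\Pi_K\chi_\Ld\Psi_\eps\|_{L^\infty_TL^\infty_x}\les_\omega K^\nu$ for every $\nu>0$. By Bernstein's inequality and the chain rule, $\|(1-\Dl)^jD\|_\infty\les_{\omega,j}K^{\al+2j+1}$ for every $j$. Since $|n|\sim N$ on the support of $P_NQ_L$, \eqref{G} yields
\begin{equation}\label{negl}
\|P_NQ_LD\|_{L^2\cap L^\infty}\les_\omega N^{1-2j}K^{\al+2j+1}\le N^{-2}
\end{equation}
for $j$ large. This is stronger than required.

\smallskip\noindent
\textbf{Case 3: cone pieces with $N\le K^{1+\kk}$.}
We claim that
\begin{equation}\label{cone}
\|P_NQ_LD\|_{L^2\cap L^\infty}\les_\omega K^{C\kk}
\begin{cases}K^{\al-1}N&\text{always},\\K^{\al-3/2}(\eps K)^{\al'-\al}NL^{1/2}&\text{if }\eps K\ge16.\end{cases}
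\end{equation}
Indeed, \eqref{m1}, \eqref{m3} and \eqref{G} give these bounds for the moments of $P_NQ_LD(t,x)$, with an extra factor $\jb{\operatorname{dist}(t,[0,T])}^{-2}$. They thus hold for the moments of all $L^p(\R\times\T^2)$ norms with $2\le p<\infty$. The spectrum lies in $\{|\tau|\les N^2,\ |n|\les N\}$, so Bernstein's inequality gives the $L^\infty$ norm at a cost $N^{4/p}$. Finally, the kernel $G$ is Lipschitz in $\eps\in[L^{-1},1]$, in the weighted norm of \eqref{G}, with a constant polynomial in $N$. Lemma \ref{kol}, applied on each dyadic range of $\eps$, proves \eqref{cone}.

We now multiply by the two weights. The first line of \eqref{cone} times $N^{-s}$ is $\les K^{\al-s+C\kk}$. For the weight $N^{-\ta}L^{-s/2}$, we show that the result is
\begin{equation}\label{c1}
\les K^{\al-\frac{1+s}2+C\kk}(1+\eps K)^{c_1}\qquad\text{for some }0\le c_1<\tfrac{1+s}2-\al.
\end{equation}
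\begin{itemize}
\item If $\al<\frac12$, use the first line of \eqref{cone} and $L\ge\eps^{-1}$. This gives \eqref{c1} with $c_1=s/2$.
\item If $\eps K<16$, the same computation gives \eqref{c1} with $c_1=0$.
\item If $\al\ge\frac12$ and $\eps K\ge16$, then $s>\frac12$, and we can choose $\max(\al,\frac34)<\al'<\frac{1+s}2$. The second line of \eqref{cone} and $L\le N$ give \eqref{c1} with $c_1=\al'-\al$.
\end{itemize}
Since $K\ges1+\eps K$, \eqref{c1} implies \eqref{sto1} with $c=\max(0,c_1-\frac{1-s}2)<s-\al$.

\smallskip
For \eqref{sto2}, we repeat the argument with \eqref{m2} in place of \eqref{m1} and \eqref{triv}. We now apply Lemma \ref{kol} on each dyadic range of $\eps$, with $H\sim\eps^{-1}\ge K$. The bounds of Case 1 and the first line of \eqref{cone} gain a factor $\eps K$, and the losses $K^{C\kk}$ become $\eps^{-C\kk}$. The second line of \eqref{cone} is not needed, since $\eps K\le1$. In Case 2, we apply \eqref{negl} to $D^K_\eps$ and $D^K_0$ separately and use $N\ge\eps^{-1}$. \qed

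\section{Well-posedness and convergence of the dynamics}\label{S5}

\subsection{A product estimate}
This subsection and the next are deterministic, and $\eps\in[0,1]$ is fixed. For $f\in L^2$, define
\[\|f\|_{Z_q}=\sup_{(N,L)\in\A_\eps}(NL)^\ta\|T_{N,L}f\|_q,\qquad\|f\|_X=\big\||\pp_\eps|^{1/2}\ft f\,\big\|_{L^2_{\tau,n}}.\]
For a real $y\in L^2$, let
\[M(y)=\inf\Big\{1+\|y_1\|_{Z_4}+\|y_2\|_{H^s(\R\times\T^2)}^{1/2}:\ y=y_1+y_2,\ y_1,y_2\text{ real}\Big\}.\]

Put $\LL=L^{4/3}+L^2$ and $\LL_1=L^1+L^2$. Then $\LL\subset\LL_1$ and $L^4\cdot\LL\subset\LL_1$, and $\LL_1$ pairs with $L^2\cap L^\infty$. Test functions will be measured by the following seminorm. For $f\in L^2$, let $\|f\|_*$ be the infimum of the numbers $A$ with these two properties:
\begin{enumerate}
\item[(a)] $\|\dl_hf\|_\LL\le A|h|^\ta$ for all $h\in\R^3$.
\item[(b)] For each $(N,L)\in\A_\eps$ with $N\ge16$, we can write $\wt P_Nf=f^\flat+f^\sharp$ with
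\[\|f^\flat\|_\LL\le AN^{-\ta},\qquad\|f^\sharp\|_{\LL_1}\le A(NL)^{-\ta}.\]
Here $f^\flat$ has spectrum in $\{\mu\le2^{-7}L\}$, and $f^\flat=0$ if $L<2^{10}L_0$.
\end{enumerate}
Once $(N,L)$ is fixed, we write $S=S_{2^{-10}L}$. Multiplication by a function of the form $Sa$ changes $\mu$ by at most $\sqrt2\cdot2^{-9}L$ on the spectrum. Hence \eqref{sep} implies
\begin{equation}\label{orth}
\jb{T_{N,L}\Ta,(Sa)f^\flat}=0.
\end{equation}
We also note the following consequence of \eqref{kern}:
\begin{equation}\label{leib}
\wt P_N(fg)=f\wt P_Ng+g\wt P_Nf+\int k(h)\,\dl_{h/N}f\,\dl_{h/N}g\,dh.
\end{equation}

\begin{lemma}\label{test}
\textup{(i)} Let $q\in\{\frac43,2,4\}$. Then \textup{(a)} and \textup{(b)} hold with $A\les\|f\|_{Z_q}$, with all norms replaced by that of $L^q$, and with the spectrum of $f^\flat$ in $\{\mu\le2^{-9}L\}$. In particular, $\|f\|_*\les\|f\|_{Z_q}$ for $q=\frac43$ and $q=2$.

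\smallskip\noindent
\textup{(ii)} We have $\|fg\|_*+\|fg\|_2\les\|f\|_X\|g\|_X$.
\end{lemma}

\begin{proof}
(i) Summing over $L$ gives $\|P_Nf\|_q\les N^{-\ta}\|f\|_{Z_q}$. Property (a) follows from $\|\dl_hP_Nf\|_q\les\min(1,N|h|)\|P_Nf\|_q$. For (b), take
\[f^\flat=\wt P_N\sum_{N/8\le N'\le8N}\ \sum_{L'\le2^{-10}L}T_{N',L'}f.\]
Only cone pieces occur in this sum, and it is empty if $L<2^{10}L_0$. The remaining terms of $\wt P_Nf$ have $L'>2^{-10}L$, which gives the bound on $f^\sharp$.

(ii) By Lemma \ref{mult}, $\|f\|_{Z_2}\les\|f\|_X$. We also have $\|f\|_4\les\|f\|_X$. Indeed, on the set $\{|\pp_\eps|\le\nu\}$, which is empty unless $\nu\ges1$, we have $|\tau|\le\nu$. For each such $\tau$, the point $n$ lies in an annulus of area $O(\nu)$ and outer radius $O(\nu)$. The set therefore has measure $O(\nu^2)$ in $\R\times\Z^2$, that is, $|\pp_\eps|^{-1/2}\in L^{4,\infty}$ uniformly. The H\"older and Hausdorff-Young inequalities in Lorentz spaces give the embedding.

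Normalize $\|f\|_X=\|g\|_X=1$. Then $\|fg\|_2\les1$, and $\|\dl_h(fg)\|_{4/3}\les|h|^\ta$ by (i) with $q=2$. Split $\wt P_Nf$ and $\wt P_Ng$ as in (i), and set
\[(fg)^\flat=(Sf)g^\flat+(Sg)f^\flat.\]
This function has the required spectrum, and its $L^{4/3}$ norm is $O(N^{-\ta})$. By \eqref{leib}, the rest of $\wt P_N(fg)$ is
\[(f-Sf)g^\flat+(g-Sg)f^\flat+fg^\sharp+gf^\sharp+\int k(h)\,\dl_{h/N}f\,\dl_{h/N}g\,dh.\]
Each term is $O((NL)^{-\ta})$ in $L^1$, by the Cauchy-Schwarz inequality and \eqref{kern}.
\end{proof}

\begin{proposition}\label{prod}
Let $\Ta\in L^2\cap L^\infty$, let $y\in L^2$ be real, and put $M=M(y)$. For all $f\in L^2$ and $R\ge16$,
\[|\jb{\Ta e^{i\be y},f}|\les\|\Ta\|_{\W_\eps}\Big(R\|f\|_{\LL_1}+R^{-\kk}\big(M\|f\|_*+M^2\|f\|_2\big)\Big).\]
\end{proposition}

\begin{proof}
Choose $y=y_1+y_2$ with $\|y_1\|_{Z_4}\le2M$ and $\|y_2\|_{H^s}\le4M^2$. Write $F=e^{i\be y}=F_1F_2$, where $F_j=e^{i\be y_j}$. By Lemma \ref{test}, $\|\dl_hy_1\|_4\les M|h|^\ta$. Since $\eps\le1$, we also have $\|\dl_hF_2\|_2\les M^2|h|^s$. Interpolating this with $|F_2|=1$ and using $\ta\ge s/2$, we get
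\begin{equation}\label{F4}
\|\dl_hF\|_4\les M\big(|h|^{s/2}+|h|^\ta\big),\qquad\|F-SF\|_4\les ML^{-s/2}\quad(L\ge2^{10}).
\end{equation}

Expand $\Ta=\sum T_{N,L}\Ta$. The terms with $N\le R$ contribute $O(R\|\Ta\|_{\W_\eps}\|f\|_{\LL_1})$, because $s<1$. Set $A=M\|f\|_*+M^2\|f\|_2$. We claim that, for $N>R$,
\begin{equation}\label{piece}
|\jb{T_{N,L}\Ta,Ff}|\les\big(N^{-s}+N^{-\ta}L^{-s/2}\big)\|T_{N,L}\Ta\|_{L^2\cap L^\infty}A.
\end{equation}
The right-hand side is at most $N^{-2\kk}\|\Ta\|_{\W_\eps}A$, so summing over $L$ and $N>R$ completes the proof.

To prove \eqref{piece}, we may replace $Ff$ by $\wt P_N(Ff)$. By \eqref{kern},
\begin{gather*}
\|\wt P_N(Ff)-F_2\wt P_N(F_1f)\|_1\les N^{-s}M^2\|f\|_2,\\
|\wt P_NF_1-i\be F_1\wt P_Ny_1|\les\int|k(h)|\,|\dl_{h/N}y_1|^2\,dh.
\end{gather*}
The last integral is $O(M^2N^{-2\ta})$ in $L^2$. Apply \eqref{leib} to $F_1f$; its last term is $O(MN^{-2\ta}\|f\|_*)$ in $\LL_1$. Since $2\ta\ge s$, we conclude that
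\[\big\|\wt P_N(Ff)-F\wt P_Nf-i\be Ff\,\wt P_Ny_1\big\|_{\LL_1}\les N^{-s}A.\]

Now write $\wt P_Nf=f^\flat+f^\sharp$ and, by Lemma \ref{test}, $\wt P_Ny_1=y_1^\flat+y_1^\sharp$. The terms $Ff^\sharp$ and $Ffy_1^\sharp$ are $O((NL)^{-\ta}A)$ in $\LL_1$. The other two terms vanish unless $L\ge2^{10}L_0$. In that case \eqref{orth} allows us to replace them by
\[(F-SF)f^\flat\qquad\text{and}\qquad\big(Ff-S(Ff)\big)y_1^\flat.\]
By \eqref{F4}, the first is $O(N^{-\ta}L^{-s/2}M\|f\|_*)$ in $\LL_1$. For the second, \eqref{kern}, \eqref{F4} and property (a) give
\[\|Ff-S(Ff)\|_\LL\les L^{-s/2}\big(\|f\|_*+M\|f\|_2\big),\]
while $\|y_1^\flat\|_4\les MN^{-\ta}$. This proves \eqref{piece}.
\end{proof}

\subsection{Uniform bounds and stability}
We consider the equation
\begin{equation}\label{veq}
v=\I_\eps\big(-\im(\Ta e^{i\be(\Phi+v)})+\EE\big).
\end{equation}
Here $\Ta\in L^\infty$ and the real function $\EE\in L^2$ are supported in $0\le t\le T$, and $\Phi$ is real. The nonlinearity is bounded and Lipschitz, and $\|\I_\eps F\|_{L^\infty_tL^2_x}\les\|F\|_2$. So Picard iteration gives a unique solution $v\in C(\R;L^2(\T^2))$. It vanishes for $t\le0$, and it belongs to $H^1(\R\times\T^2)$ by \eqref{plow}. We assume that, for some $A_0\ge1$,
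\begin{equation}\label{size}
\|\Ta\|_{\W_\eps}+\|\Phi\|_{H^s(\R\times\T^2)}+\|\EE\|_2\le A_0.
\end{equation}
The next two estimates depend neither on $\eps$ nor on $\|\Ta\|_\infty$.

\begin{proposition}\label{apriori}
Under \eqref{size}, we have $M(\Phi+v)+\|v\|_{H^{1-\ta}_tL^2_x}\les_{A_0}1$.
\end{proposition}

\begin{proof}
The quantity $M=M(\Phi+v)$ is finite, since $v\in H^1$. Let $\NN=-\im(\Ta e^{i\be(\Phi+v)})$. By Proposition \ref{prod}, every real $f\in L^2$ satisfies
\begin{equation}\label{dual}
|\jb{\NN,f}|\le a_1\|f\|_*+a_2\|f\|_2,\qquad a_1\sim A_0R^{-\kk}M,\quad a_2\sim A_0(R+R^{-\kk}M^2).
\end{equation}
By the Hahn-Banach theorem, $\NN=\NN_1+\NN_2$ with real $\NN_j\in L^2$ such that $|\jb{\NN_1,f}|\le a_1\|f\|_*$ and $\|\NN_2\|_2\le a_2$. Set
\[y_1=\I_\eps\NN_1,\qquad y_2=\Phi+\I_\eps(\NN_2+\EE).\]
By \eqref{plow}, $\|y_2\|_{H^s}\les A_0+a_2$.

To estimate $y_1$, take a real $g\in L^{4/3}\cap L^2$ with $\|g\|_{4/3}=1$, and put $f=\I_\eps^*T_{N,L}g$. By Lemma \ref{test}, Lemma \ref{mult} and \eqref{overlap},
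\[\|f\|_*\les\|f\|_{Z_{4/3}}\les N^{2\kk}(NL)^{\ta-1}\le(NL)^{-\ta},\]
where we used $1-2\ta=2\kk$. Since $\jb{T_{N,L}y_1,g}=\jb{\NN_1,f}$, this shows $\|y_1\|_{Z_4}\les a_1$. Therefore
\[M\les1+a_1+(A_0+a_2)^{1/2}\les(A_0R)^{1/2}+\big(A_0R^{-\kk}+(A_0R^{-\kk})^{1/2}\big)M.\]
For $R$ large in terms of $A_0$, the last term can be absorbed, and $M\les_{A_0}1$.

Returning to \eqref{dual}, Lemmas \ref{test} and \ref{mult} give $|\jb{\NN+\EE,f}|\les_{A_0}\||\pp_\eps|^\ta\ft f\,\|_{L^2}$. By duality, $\||\pp_\eps|^{1-\ta}\ft v\,\|_{L^2}\les_{A_0}1$, and we conclude by \eqref{plow}.
\end{proof}

\begin{proposition}\label{stab}
Let $v$ and $\wt v$ solve \eqref{veq} with data $(\Ta,\Phi,0)$ and $(\wt\Ta,\Phi,\EE)$ respectively, both satisfying \eqref{size}. Then
\[\|v-\wt v\|_{C_TL^2_x}\les_{A_0}\big(\|\Ta-\wt\Ta\|_{\W_\eps}+\|\EE\|_2\big)^{1-\kk}.\]
\end{proposition}

\begin{proof}
We use an exponential weight in time, as in \cite{Z1}. Put $y=\Phi+v$, $\wt y=\Phi+\wt v$ and $w=e^{-\ld t}(v-\wt v)$, where $\ld\ge1$. Then
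\[\pp_\eps(\ld+\dt,\nabla)\,w=-\im(\Ta G)\,w-e^{-\ld t}\big(\im((\Ta-\wt\Ta)e^{i\be\wt y})+\EE\big),\]
where $G=i\be\int_0^1e^{i\be(ay+(1-a)\wt y)}\,da$. By Proposition \ref{apriori},
\[M(ay+(1-a)\wt y)\le M(y)+M(\wt y)\les_{A_0}1.\]
On the support of the last term of the equation, we may replace $e^{-\ld t}$ by a function $e_\ld\in C_c^\infty(\R)$. Its norm in $X$ is bounded uniformly in $\eps$.

Write $\pp=\pp_\eps(\ld+i\tau,n)$ and $E=\||\pp|^{1/2}\ft w\|_{L^2}$, which is finite. Define the real function $f$ by $\ft f=|\pp|^{-1}\pp\,\ft w$. By \eqref{plam},
\[\|w\|_X+\|f\|_X+\ld^{1/2}(\|w\|_2+\|f\|_2)\les E.\]
Pair the equation with $f$. Apply Proposition \ref{prod} with the test functions $wf$ and $e_\ld f$, and then Lemma \ref{test}(ii). Since $\|wf\|_{\LL_1}\les\ld^{-1}E^2$, we obtain
\[E^2\le C(A_0)\big(R\ld^{-1}+R^{-\kk}\big)E^2+C(A_0,\ld)\big(\|\Ta-\wt\Ta\|_{\W_\eps}+\|\EE\|_2\big)E.\]
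Choosing first $R$ and then $\ld$ large, we get $E\les_{A_0}\|\Ta-\wt\Ta\|_{\W_\eps}+\|\EE\|_2$.

By \eqref{plow}, $E$ controls $v-\wt v$ in $H^{1/2}([0,T];L^2_x)$. Interpolate this, with weights $1-\kk$ and $\kk$, against the $H^{1-\ta}_tL^2_x$ bound of Proposition \ref{apriori}. The resulting time regularity exceeds $\frac12$, and Sobolev's embedding finishes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{THM}}
We work on the event where the continuity of $(\eps,t)\mapsto\Psi_\eps(t)$, Lemma \ref{lin}(ii), and Proposition \ref{sto} hold, the latter along a sequence $\kk\to0$. This event has probability one and does not depend on the data. Constants may now depend on $\omega$ and on $\|(\phi_0,\phi_1)\|_{\HH^s}$.

\smallskip\noindent
\textbf{Step 1: Construction of the solutions.}
For $\kk$ small, $c+C\kk<s-\al$. Summing \eqref{sto1}, we find that the norms $\|\Ta^K_{\eps,\Ld}\|_{\W_\eps}$ are bounded uniformly in $\eps$, $\Ld$ and $K$, and that
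\begin{equation}\label{tail}
\sup_{K'\ge K}\|\Ta^{K'}_{\eps,\Ld}-\Ta^K_{\eps,\Ld}\|_{\W_\eps}\les K^{\al-s+C\kk}(1+\eps K)^c.
\end{equation}
The right-hand side tends to $0$ as $K\to\infty$, uniformly in $\eps$.

Let $v^K_\eps$ solve \eqref{veq} with data $(\Ta^K_\eps,\Phi_\eps,0)$. By Lemma \ref{lin}(i) and Proposition \ref{stab}, $v^K_\eps$ converges in $C_TL^2_x$, uniformly in $\eps$, to a limit $v_\eps$. Moreover,
\begin{equation}\label{vtail}
\|v_\eps-v^K_\eps\|_{C_TL^2_x}\les K^{\al-s+C\kk}\qquad\text{if }\eps K\le1.
\end{equation}

On $[0,T]$, the solution of \eqref{SGreg} is $u_{\eps,\Ld}=\chi_\Ld\Psi_\eps+\Phi_\eps+v_{\eps,\Ld}$, where $v_{\eps,\Ld}$ solves \eqref{veq} with data $(\Ta^{K'}_{\eps,\Ld},\Phi_\eps,0)$ for any $K'\ge2\Ld$. If $K$ is the largest dyadic number not exceeding $\Ld$, then $\Ta^K_{\eps,\Ld}=\Ta^K_\eps$. So \eqref{tail} and Proposition \ref{stab} show that $v_{\eps,\Ld}\to v_\eps$ in $C_TL^2_x$, uniformly in $\eps$. Also $\chi_\Ld\Psi_\eps(t)\to\Psi_\eps(t)$ in $H^{-\s}$ uniformly in $(\eps,t)$, because the values $\Psi_\eps(t)$ form a compact set. This proves (i).

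\smallskip\noindent
\textbf{Step 2: Convergence of the remainders.}
Given $\eps\in(0,1]$, let $K$ be dyadic with $\frac12<\eps K\le1$. Summing \eqref{sto2}, we get
\begin{equation}\label{Tdiff}
\|\Ta^K_\eps-\Ta^K_0\|_{\W_\eps}\les\eps^{s-\al-C\kk}.
\end{equation}
In particular, $\Ta_0^K$ is bounded in $\W_\eps$. Let $\NN=-\im(\Ta^K_0e^{i\be(\Phi_0+v_0^K)})$, so that $v_0^K=\I_0\NN$, and put $\wt v=\I_\eps\NN$. By \eqref{triv}, $\|\NN\|_2\les\eps^{-\al}$. Hence \eqref{ddiff} gives
\begin{equation}\label{vt}
\|\wt v-v_0^K\|_2\les\eps^{2-\al},\qquad\|\wt v-v_0^K\|_{C_TL^2_x}\les\eps^{1-\al}.
\end{equation}
The function $\wt v$ solves \eqref{veq} with data $(\Ta^K_0,\Phi_\eps,\EE)$, where
\[\EE=\im\Big(\Ta^K_0\big(e^{i\be(\Phi_\eps+\wt v)}-e^{i\be(\Phi_0+v_0^K)}\big)\Big).\]
By \eqref{triv}, \eqref{vt} and Lemma \ref{lin}(i),
\[\|\EE\|_2\les\eps^{-\al}(\eps+\eps^{2-\al})\les\eps^{1-\al}.\]
Proposition \ref{stab} and \eqref{Tdiff} now yield $\|v^K_\eps-\wt v\|_{C_TL^2_x}\les\eps^{s-\al-C\kk}$. We combine this with \eqref{vt} and with \eqref{vtail}, applied to both $v_\eps$ and $v_0$, to obtain
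\[\|v_\eps-v_0\|_{C_TL^2_x}\les\eps^{s-\al-C\kk}.\]
Since $\kk$ is arbitrarily small, (ii) follows for $s<1$. If the data have regularity $s\ge1$, we apply this along a sequence of exponents increasing to $1$.

\smallskip\noindent
\textbf{Step 3: The exact error.}
Let $\s<\min(s,1)-\al$. By (ii) and Lemma \ref{lin}(i), both $v_\eps-v_0$ and $\Phi_\eps-\Phi_0$ are $o(\eps^\s)$ in $C_TH^{-\s}_x$. Hence \eqref{exact} follows from Lemma \ref{lin}(ii). Convergence for larger $\s$ follows from convergence for a smaller one. This completes the proof of Theorem \ref{THM}. \qed

\end{document}
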